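# Highly supersymmetric backgrounds are Freund–Rubin spaces, plane waves or Gödel universes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Killing spinors of a background of eleven-dimensional supergravity generate a Lie superalgebra, and their squares generate an invariant cone of causal Killing vector fields. If there are more than 16 Killing spinors, every null geodesic is an orbit of a field in this cone. Our main result is the local classification of all such backgrounds. They are $AdS_4\times S^7$, $AdS_7\times S^4$, an explicit family of homogeneous plane waves, and three Gödel universes, with 20, 20 and 18 Killing spinors.

## 1 Introduction to supergravity backgrounds

In [A-C-D-S] Killing spinors were shown to be odd Killing vector fields of a supermanifold. We determine all backgrounds of eleven-dimensional supergravity which have more than half of the 32 possible odd symmetries. This section fixes the language and lists the examples. Theorem 2 in 3.5 states that the list is complete.

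The answer was known for 32 Killing spinors [F-P], for at least 30 [G-G-P1], for more than 26 under a restriction on the 4-form [D-G-S], and for warped anti-de Sitter products with compact internal space [G-G-P2]. The general problem is discussed in [F-S] and [D-G-S].

1.1 **Killing spinors.** Let $(M,g)$ be an eleven-dimensional spin manifold of signature $(-,+,\dots,+)$ with a closed 4-form $F$. The spinor bundle is real of rank 32. Vectors and forms are identified by $g$ and act by Clifford multiplication, with $XY+YX=2g(X,Y)$. The volume form acts as $1$.

**Definition 1.** A *Killing spinor* is a solution of
$$\nabla_X\varepsilon=\beta_X\varepsilon,\qquad \beta_X=\tfrac1{24}(XF-3FX).$$
We call $(M,g,F)$ a *highly supersymmetric background* if the space $\mathfrak k_1$ of Killing spinors has dimension $N>16$.

We assume $N>16$ throughout. Then the field equations hold [F-S]:
$$\mathrm{Ric}(X,X)=\tfrac12|\iota_XF|^2-\tfrac16|F|^2g(X,X),\qquad d*F=\pm\tfrac12F\wedge F. \tag{1}$$
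Our results are local. We take for $M$ a ball around a point $p$, so small that $N$ does not grow on shrinking it. We put $T=T_pM$ and regard $\mathfrak k_1$ as a subspace of the spinor module $S$ at $p$.

On $S$ there is a symplectic form with $(X\varepsilon,\varepsilon')=-(\varepsilon,X\varepsilon')$, such that $b_X(\varepsilon,\varepsilon')=(\varepsilon,X\varepsilon')$ is positive definite for future timelike $X$. Define
$$g([\varepsilon,\varepsilon'],X)=-b_X(\varepsilon,\varepsilon'),\qquad \Omega_{\varepsilon,\varepsilon'}(X,Y)=(\varepsilon,(X\wedge Y)\varepsilon'),\qquad \Omega_\varepsilon=\Omega_{\varepsilon,\varepsilon}.$$
For $\varepsilon\ne0$ the square $[\varepsilon,\varepsilon]$ is non-zero and future causal. A Killing field $X$ acts on spinors by $L_X=\nabla_X-\nabla X$, where $\nabla X\in\mathfrak{so}(T)$ acts by the spin representation.

**Theorem 1** ([G-P], [F-M-P]). *For $\varepsilon\in\mathfrak k_1$ the field $K=[\varepsilon,\varepsilon]$ is Killing, and*
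$$L_KF=0,\qquad d\Omega_\varepsilon=\pm\iota_KF,\qquad L_K\varepsilon=0,\qquad \iota_K\Omega_\varepsilon=0,$$
*with a universal sign. The last two equations are algebraic identities, valid for every spinor and 4-form at a point. With $\mathfrak k_0=[\mathfrak k_1,\mathfrak k_1]$, the sum $\mathfrak k=\mathfrak k_0+\mathfrak k_1$ is a Lie superalgebra.*

The isotropy algebra $\mathfrak h\subset\mathfrak k_0$ of $p$ acts on $\mathfrak k_1\subset S$ by the spin representation. "Invariant" means $\mathfrak k_0$-invariant unless stated otherwise.

1.2 **Null vectors.** Let $n\in T$ be future null. The space $\Delta_n=\ker n=nS$ has dimension 16 and is the radical of $b_n$. It is the spinor module of $E_n=n^\perp/\mathbb Rn\cong\mathbb R^9$, with scalar product given by $[\chi,\chi']=\langle\chi,\chi'\rangle n$. For $\chi\in\Delta_n$, $\varepsilon\in S$ and $v\perp n$ we have
$$g([\chi,\varepsilon],v)=-\tfrac12\langle v\chi,n\varepsilon\rangle,\qquad g([\varepsilon,\varepsilon],n)=-\tfrac12|n\varepsilon|^2. \tag{2}$$
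Since $N>16$,
$$W_n:=\mathfrak k_1\cap\Delta_n\neq0 .$$
So every future null vector is the value of a square. In particular $\mathfrak k_0$ is transitive, which is the homogeneity theorem of [F-H]. On $E_n$ we define
$$\theta_n=-\tfrac1{12}\iota_nF,\qquad \theta_n'=-\tfrac1{12}\iota_n\nabla_nF,\qquad A_n(v,v)=g(R(v,n)n,v).$$
By (1), $\mathrm{Ric}(n,n)=\operatorname{tr}A_n=72|\theta_n|^2$.

To any 3-form $\theta$ on $\mathbb R^9$ and unit spinor $\chi$ we associate $B(v)=v\theta+3\theta v$, and $\Lambda\in\mathfrak{so}(9)$, $A$, $D$ given by
$$\langle\Lambda v,w\rangle=-\langle B(v)\chi,w\chi\rangle,\qquad A(v,v)=|B(v)\chi|^2,\qquad D=3\theta-\Lambda. \tag{3}$$
The next lemma is an infinitesimal form of the Penrose limit, cf. [B-F-P], [B-M-O].

**Lemma 1.** *Let $\chi\in W_n$ be a unit spinor, $K=[\chi,\chi]$ and $\theta=\theta_n$.*

1. *The null geodesic with initial vector $n$ is an integral curve of $K$.*
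2. *$\nabla K$ induces $\Lambda$ on $E_n$, and $A_n=A$, $\theta_n'=[\Lambda,\theta]$.*
3. *$nL_K\varepsilon=Dn\varepsilon$ at $p$, for all $\varepsilon\in\mathfrak k_1$.*

**Proof:** The function $g(K,K)\le0$ is maximal along the orbit of $p$, so $\nabla_KK=0$ there. From $n\chi=0$ we get $n\nabla_v\chi=B(v)\chi$ for $v\perp n$, and (2) gives $\nabla_vK\equiv\Lambda v$.

Along $\exp(tv)$, the coefficient of $t^2$ in $g(K,K)$ is $|\Lambda v|^2-|B(v)\chi|^2$ by (2). It is also $|\Lambda v|^2-A_n(v,v)$, because $K$ is a Jacobi field. The formula for $\theta'_n$ follows from $L_KF=0$, and the last statement from $n\beta_n=3\theta n$. $\Box$

Since $\beta_n\chi=-\theta\chi$, the algebraic identity $L_K\chi=0$ gives, for every pair $(\theta,\chi)$,
$$\Lambda\chi=-\theta\chi,\qquad\text{and hence}\qquad D(v\chi)=B(v)\chi-(\Lambda v)\chi. \tag{4}$$

By Lemma 1, invariant functions on $TM$ are conserved along null geodesics. For example, an invariant closed 1-form $\xi$ satisfies $\nabla\xi=cg$. As $|\xi|^2$ is constant, $\xi$ is parallel.

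1.3 **The three families.**

**Example 1:** The *Freund–Rubin spaces* $AdS_4\times S^7$ and $AdS_7\times S^4$ have $N=32$. Here $F$ is a multiple of the volume form of the four-dimensional factor, and every decomposable 4-form of non-zero norm occurs. They are the only backgrounds with $N=32$ and $|F|^2\ne0$ [F-P].

**Example 2:** A pair $(\theta,\chi)$ as in (3) defines the *homogeneous plane wave* $M(\theta,\chi)$:
$$g=2\,du\,dv-A(e^{-u\Lambda}x,e^{-u\Lambda}x)\,du^2+|dx|^2,\qquad F=-12\,du\wedge e^{u\Lambda}\theta,\qquad x\in\mathbb R^9 .$$
For $\theta=0$ this is flat space. There are 16 Killing spinors annihilated by $\partial_v$. Let $\chi(u)=e^{u\Lambda}\chi\in\Delta_{\partial_u}$ along $x=0$. Substitution shows (cf. [B-M-O]) that $(1+\beta_x)\chi(u)$ is a further Killing spinor if
$$\chi'=-\theta\chi,\qquad (\tfrac d{du}-3\theta)B(w)\chi=(Aw)\chi\quad\text{for all }w,$$
where $\theta$, $B$, $A$ are taken at time $u$.

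The first equation is (4). The second reads $DB(w)\chi+B(\Lambda w)\chi=-(Aw)\chi$. To check it, write $B(w)\chi=-(\Lambda w)\chi+c(w)$ with $c(w)\perp\mathbb R^9\chi$. Then
$$A=\Lambda^t\Lambda+c^tc,\qquad D(w\chi)=-2(\Lambda w)\chi+c(w).$$
The Clifford identity $\sum B(e_i)^tB(e_i)=72|\theta|^2$ gives
$$\operatorname{tr}D^tD=144|\theta|^2+2\operatorname{tr}_{\mathbb R^9}\Lambda^t\Lambda=4\operatorname{tr}_{\mathbb R^9}\Lambda^t\Lambda+2\operatorname{tr}c^tc .$$
So the remaining block of the skew operator $D$ vanishes, and $D\xi=-(c^t\xi)\chi$ for $\xi\perp\mathbb R^9\chi$. The second equation follows. Hence $N>16$.

**Example 3:** On $\mathbb R\times\mathbb R^{10}$, oriented by $(\partial_t,\partial_1,\dots,\partial_{10})$, put $\kappa_j=dx^{2j-1}\wedge dx^{2j}$, $\kappa=\sum\kappa_j$ and $\sigma=\sum\sigma_j\kappa_j$. Let
$$g=-(dt+\vartheta)^2+|dx|^2,\qquad d\vartheta=\sigma,\qquad F=\kappa\wedge\sigma,$$
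where $(\sigma_1,\dots,\sigma_5)$ is a non-zero multiple of
$$(1,-1,0,0,0),\qquad(1,1,-1,-1,0)\qquad\text{or}\qquad(1,1,1,-1,-2). \tag{5}$$
These *Gödel universes* were found in [G-G-H-P-R], [B-G-H-V] and [H-T], respectively. They have $N=20,20,18$ [H-T].

## 2 Backgrounds with a flux-free null vector

2.1 **Weights.**

**Definition 2.** A null vector $n$ is *flux-free* if $\theta_n=0$, or equivalently $\mathrm{Ric}(n,n)=0$.

In this section $n$ is flux-free, except in Lemmas 3 and 4. Choose a null vector $\bar n$ with $g(n,\bar n)=-1$. The boost in their plane grades all tensors and spinors, with $n$ of weight $1$ and $\bar n$ of weight $-1$. Then $F=F_0+F_1$ has weights $0$ and $1$ only.

**Lemma 2.** *$R$ and $\nabla F$ have weights $\ge0$. If $F_0=0$, they have weight $2$ only.*

**Proof:** The generators $z\in\mathbb R^9$ of the null rotations fixing $\bar n$ commute and lower weights by one. For $n'=e^{-z}n$, the form $\theta_{n'}$ corresponds to the part of weight $-1$ of $e^zF$. It is $O(|z|^j)$, where $j=1$ in general and $j=2$ if $F_0=0$. The parts of weight $-2$ of $e^zR$ and $e^z\nabla F$ correspond to $A_{n'}$ and $\theta'_{n'}$. By Lemma 1 they are $O(|z|^{2j})$.

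The Weyl tensor, the trace-free Ricci tensor and the trace-free part of $\nabla F$ lie in irreducible modules of lowest weight $-2$. In such a module, a non-zero element $\tau$ of weight $i$ has $z^{i+2}\tau\neq0$ for some $z$. Hence these tensors have weights $\ge2j-2$. The scalar curvature and $d*F$ are given by (1). $\Box$

**Lemma 3.** *If $F$ is decomposable and $|F|^2\ne0$, then $M$ is a Freund–Rubin space.*

**Proof:** Compare $M$ with the Freund–Rubin space having the same $F$ at $p$. There $W_n=\Delta_n$ for all null $n$. So by Lemma 1 both spaces have the same $A_n$ and $\theta'_n$ for all $n$. By irreducibility and (1), they have the same $R$ and $\nabla F$. Thus $\nabla-\beta$ is flat and $N=32$. $\Box$

**Proposition 1.** *If $F_0=0$, then $M$ is one of the waves $M(\theta,\chi)$.*

**Proof:** If $F=0$, Lemma 2 applies to all $n$ and gives $R=0$. Otherwise $\mathrm{Ric}$ is a non-zero multiple of $n\otimes n$, and by Lemma 2 $\nabla\mathrm{Ric}$ is a multiple of $n\otimes n\otimes n$. So the null line is parallel. Lemma 2 also shows that $R$ annihilates $n$, and that $R(X,Y)=0$ and $\nabla_XF=0$ for $X,Y\perp n$. Hence there are Brinkmann coordinates with
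$$g=2\,du\,dv+H(u,x)\,du^2+|dx|^2,\qquad F=-12\,du\wedge\theta(u).$$

The space $\mathfrak k_1$ contains $\ker\partial_v$ at every point, and $\partial_v\cdot\varepsilon$ is parallel along the wave fronts for $\varepsilon\in\mathfrak k_1$. So for $n'=\partial_u-\frac12H\partial_v$ the space $W_{n'}$ depends on $u$ only. By Lemma 1 the same is true of $A_{n'}=-\frac12\mathrm{Hess}_xH$. Thus $H$ is quadratic in $x$.

Centre the coordinates on a transversal null geodesic. Along it, Lemma 1 and (4) give $\theta'=[\Lambda,\theta]$ and $\chi'=\Lambda\chi$. Since $\Lambda$ depends equivariantly on $(\theta,\chi)$, the solution is the rotation $e^{u\Lambda}$ of the initial data. $\Box$

2.2 **The graded limit.** Embed $\mathfrak k$ in $(T+\mathfrak{so}(T))+S$ by $X\mapsto(X,\nabla X)(p)$ and $\varepsilon\mapsto\varepsilon(p)$. The brackets are universal expressions in $R$ and $F$. By Lemma 2 they respect the filtration by weights $\ge i$.

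The associated graded algebra $\tilde{\mathfrak k}$ is the limit of the images of $\mathfrak k$ under boosts. Its odd part $\tilde{\mathfrak k}^++\tilde{\mathfrak k}^-$, of weights $\pm\frac12$, has dimension $N$, so its even part is transitive. Its brackets are those defined by $R_0$ and $F_0$, and $F_0$ is invariant and closed for these brackets. By the reconstruction theorem of [F-S], such an algebra consists of Killing spinors and $F$-preserving Killing fields of a highly supersymmetric background $\tilde M$, with 4-form $F_0$ at the base point.

**Proposition 2.** *If $F_0\ne0$, then $\tilde M$ is a Freund–Rubin space.*

**Proof:** We work on $\tilde M$. Write $F=n\wedge\bar n\wedge\varphi+G$ with transversal forms $\varphi$, $G$, and put $\rho=\frac13|\varphi|^2+\frac16|G|^2>0$. By (1), $\mathrm{Ric}+\rho g$ annihilates $n$ and $\bar n$, and on a transversal vector $z$ it equals $\frac12(|\iota_zG|^2+|z\wedge\varphi|^2)$. Let $T_0$ be its kernel, $\dim T_0=q+2$, and $T_1=T_0^\perp$. Then
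$$F=F_e+G,\qquad F_e=\mathrm{vol}_{T_0}\wedge\xi,\qquad \xi\in\Lambda^{2-q}T_1,\quad G\in\Lambda^4T_1,\quad|\xi|=|\varphi| .$$

All null vectors of $T_0$ are flux-free. By Lemma 2, $R$ and $\nabla F$ are therefore $\mathfrak{so}(T_0)$-invariant. The same holds for $\nabla\mathrm{Ric}$, and so for the second fundamental forms of the distributions $T_0$ and $T_1$. That of $T_1$ vanishes. That of $T_0$ is $g(u,u')H$ plus a skew part, and the skew part vanishes if $q\ge1$. The norm of the $T_0$-component of a null geodesic is conserved, which gives $H=0$.

*The case $q=0$.* Write $(\nabla_n\bar n)^{T_1}=h/2$, and let $k$ be the sectional curvature of $T_0$. O'Neill's formula gives $-\rho=k-\frac14|h|^2$. The isotropy preserves $T_0$, so the parts of weight $\pm1$ of $\tilde{\mathfrak k}$ are lines. They are spanned by fields $P_\pm$ with values $n$, $\bar n$.

These fields preserve $T_0$, so $\nabla_{\bar n}P_+=h/2=-\nabla_nP_-$. The identity $\nabla[X,Y]=[\nabla Y,\nabla X]+R(X,Y)$ now gives
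$$[P_-,[P_-,P_+]]=(\tfrac34|h|^2-k)P_-=(\rho+\tfrac12|h|^2)P_- .$$
By symmetry we may assume $\dim\tilde{\mathfrak k}^+\ge9$. For $\chi\in\tilde{\mathfrak k}^+\subset\Delta_n$ we have $[\chi,\chi]=|\chi|^2P_+$ and
$$L_{P_-}\chi=\bar n\,\Theta\chi,\qquad \Theta=\pm\tfrac16\varphi-\tfrac1{12}G+\tfrac14h .$$
Apply $(\operatorname{ad}P_-)^2$ to $[\chi,\chi]$ and use $|\bar n\psi|^2=2|\psi|^2$. This yields
$$|\Theta\chi|^2=\left(\tfrac1{12}|\varphi|^2+\tfrac1{24}|G|^2+\tfrac18|h|^2\right)|\chi|^2 .$$
The factor is at least twice the mean eigenvalue $\frac1{36}|\varphi|^2+\frac1{144}|G|^2+\frac1{16}|h|^2$ of $\Theta^t\Theta$. This cannot hold on 9 out of 16 dimensions.

*The case $q\ge1$.* Now $\tilde M$ is a product. Its Lorentzian factor has constant curvature $-\rho/(q+1)$, and $F$ is parallel along this factor. For $u\in T_0$ we have $\beta_u=-\frac1{12}u\Pi$, where $\Pi=G-2F_e$. Take transposes with respect to $b_e$, for a unit timelike $e\in T_0$. The curvature of $\nabla-\beta$ along $T_0$ annihilates the Killing spinors, so they lie in the eigenspace of $\Pi^t\Pi=(G+2F_e)(G-2F_e)$ with eigenvalue
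$$\nu=\frac{12|\xi|^2+6|G|^2}{q+1}.$$
The mean eigenvalue of $\Pi^t\Pi$ is $4|\xi|^2+|G|^2$.

- Let $q=1$. The eigenspace is a sum of spinor modules of $\mathfrak{so}(1,2)$, so its dimension is at least 18. The trace gives $11|G|^2\le10|\xi|^2$, whence $\mathrm{Ric}(\xi,\xi)\le\frac13(|G|^2-|\xi|^2)|\xi|^2<0$. But $\xi$ is invariant and closed, hence parallel, a contradiction.
- Let $q=2$. Then $\Pi^t\Pi=G^2+4|\xi|^2$. So $G^2=2|G|^2$ on more than half of $S$, and $G=0$.
- Let $q\ge3$. Then $\xi=0$ and $G=ae_{3456}+be_{1256}+ce_{1234}$. This operator has four eigenvalues of multiplicity 8 with sum zero, and at least three of them have square $\nu$. If they are $(\lambda,\lambda,\lambda,-3\lambda)$, then $q=3$ and $\nu=\frac92\lambda^2$, a contradiction. So they are $(\lambda,\lambda,-\lambda,-\lambda)$, and $G$ is decomposable.

Lemma 3 finishes the proof. $\Box$

2.3 **Rigidity of the Freund–Rubin spaces.** The following lemma holds for any highly supersymmetric background. Note that if $\mathfrak r\subset\mathfrak k_0$ is an ideal and $n\perp\mathfrak r(p)$, then $\mathfrak r$ preserves $b_n$ on $\mathfrak k_1$, and hence $W_n$.

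**Lemma 4.** *Let $\mathfrak r\subset\mathfrak k_0$ be a compact simple ideal with $\mathfrak r(p)$ spacelike. Suppose that, for $n$ in an open subset of the null cone of $\mathfrak r(p)^\perp$, the $\mathfrak r$-module $W_n$ is irreducible of constant dimension $\ge5$. Then these $n$ are flux-free.*

**Proof:** Put $W=W_n$. The $\mathfrak r$-module $[W,W]$ has values in $\mathbb Rn$, so it does not contain $\mathfrak r$ and is trivial. By irreducibility, $[\chi,\chi']=\langle\chi,\chi'\rangle K$ on $W$, for a single field $K$ commuting with $\mathfrak r$ and $W$.

Suppose that $\operatorname{ad}K$ has a non-zero eigenvalue on $\mathfrak k^{\mathbb C}$. The generalized eigenspace is a graded module over the Clifford algebra of $W$. So the simple algebra $\mathfrak{so}(W)=\Lambda^2W$ acts faithfully on its even part. This action is $\mathfrak r$-equivariant, and $\mathfrak r$ acts trivially on the even part, which lies in $[K,\mathfrak k_0^{\mathbb C}]$. Then $\mathfrak r$ acts trivially on $\Lambda^2W$, which is absurd. Thus $\operatorname{ad}K$ is nilpotent, and by Lemma 1 the skew operator $D$ vanishes on $n\mathfrak k_1$.

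Let $z\perp n$, $z\perp\mathfrak r(p)$, and let $\chi\in W$ be a unit spinor. Differentiating $n\chi=0$ in the direction $z$ gives $z\chi\in n\mathfrak k_1$. So $D(z\chi)=0$. By (3) and (4), $\Lambda z=0$ and $A(z,z)=0$.

For $X,X'\in\mathfrak r$ we have $2g(\nabla_XK,X')=g([X,X'],K)=0$ at $p$. Hence $\Lambda=0$. Since $X$ is a Jacobi field commuting with $K$, we get $AX(p)=-\Lambda^2X(p)=0$. Therefore $\operatorname{tr}A_n=0$. $\Box$

**Proposition 3.** *If $F_0\neq0$, then $M$ is a Freund–Rubin space.*

**Proof:** If there is a second flux-free direction, take it as $\bar n$. Then $F=F_0$, and Proposition 2 and Lemma 3 apply. So assume that $\mathbb Rn$ is the only one. Then $\mathfrak h$ has weights $\ge0$, and the part of weight $-1$ of $\tilde{\mathfrak k}$ is a line $\mathbb RP$.

The symmetry superalgebra $\mathfrak f\supset\tilde{\mathfrak k}$ of $\tilde M$ is the superconformal algebra of $\mathbb R^{1,q}$, where $q=2$ or $5$ [F]. It is graded by the dilatation, with
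$$\mathfrak f_{-1}=\mathbb R^{1,q},\qquad \mathfrak f_0=\mathbb R+\mathfrak{so}(1,q)+\mathfrak{so}(10-q).$$
The spaces $\mathfrak f_{\pm1/2}$ are spinor modules of dimension 16. The bracket on $\mathfrak f_{-1/2}$ is the Dirac current, and $\mathfrak f_{-1}$ maps $\mathfrak f_{1/2}$ to $\mathfrak f_{-1/2}$ by Clifford multiplication.

Put $m=\dim\tilde{\mathfrak k}^-\geq1$. Since $[\tilde{\mathfrak k}^-,\tilde{\mathfrak k}^-]=\mathbb RP$, the vector $P$ is causal. Also $\tilde{\mathfrak k}^-$ is isotropic for a non-degenerate component of the Dirac current, so $m\le8$. Hence $P:\tilde{\mathfrak k}^+\to\tilde{\mathfrak k}^-$ has a kernel, and $P$ is null. It follows that $\tilde{\mathfrak k}^-\subset P\mathfrak f_{1/2}$ and $N\le8+2m$. Thus $m\ge5$.

The even part of $\tilde{\mathfrak k}$ has a compact simple ideal $\mathfrak r$ which is irreducible on $\tilde{\mathfrak k}^-$ and transitive on the sphere, with semisimple isotropy $\mathfrak r_0$. To see this, consider the two values of $q$.

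- If $q=5$, then by transitivity on $S^4$ the part of weight zero projects onto $\mathfrak{so}(5)$. Its projection to $\mathfrak{so}(1,5)$ fixes a null line, so contains no $\mathfrak{so}(5)$. Hence it contains $\mathfrak r=\mathfrak{so}(5)$, which is irreducible on $P\mathfrak f_{1/2}=\mathbb H^2$.
- If $q=2$, then $\mathfrak f_{\pm1/2}=\mathbb R^2\otimes\mathbb R^8$ and $\tilde{\mathfrak k}^-=a\otimes U$. Some $\psi\in\tilde{\mathfrak k}^+$ has $P\psi=a\otimes u\ne0$, and the $\mathfrak{so}(8)$-components of $[\tilde{\mathfrak k}^-,\psi]$ fill $u\wedge U$. They generate $\mathfrak r=\mathfrak{so}(U)$, which does not embed in $\mathfrak{so}(2,3)$. So $\mathfrak r\subset\tilde{\mathfrak k}$, and it is an ideal because $U$ is preserved. It acts on $S^7$ by a spin representation, with isotropy $\mathfrak{sp}(1)$, $\mathfrak{su}(3)$, $\mathfrak g_2$ or $\mathfrak{spin}(7)$.

By Levi's theorem, $\mathfrak r$ lifts to the part of $\mathfrak k_0$ of weights $\ge0$. Then $\mathfrak k\cong\tilde{\mathfrak k}$ as $\mathfrak r$-modules, so $\mathfrak r$ is an ideal of $\mathfrak k_0$. We have $\mathfrak r(p)\subset n^\perp$ and $\mathfrak r_0(p)\subset\mathbb Rn$. A compact semisimple algebra has no subalgebra of codimension one. Hence $\mathfrak r_0\subset\mathfrak h$, and $\mathfrak r(p)$ is spacelike.

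For every null $n'\perp\mathfrak r(p)$ not proportional to $n$, the non-zero module $W_{n'}$ injects into $\mathfrak k_1/W_n\cong\tilde{\mathfrak k}^-$. By Lemma 4, $n'$ is flux-free. This is a contradiction. $\Box$

## 3 Backgrounds without flux-free null vectors

In 3.1–3.4 we assume that $\mathrm{Ric}$ is positive on all null vectors. By Finsler's lemma, some $\mathrm{Ric}+cg$ is positive definite. This Riemannian metric is preserved by all Killing fields. So $\mathfrak h$ is compactly embedded in $\mathfrak k_0$, and the centralizer of a transitive subalgebra is a compact Lie algebra.

3.1 **The invariant cone.** The sums of squares form a closed, pointed, generating, invariant convex cone $C\subset\mathfrak k_0$. Such cones in Lie superalgebras were studied in [N-S]. By 1.2, the values of $C$ at $p$ fill the future causal cone. By Spindler's structure theorem [N-O, Thm. 2.5], a Lie algebra with such a cone has the form
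$$\mathfrak k_0=\mathfrak l+V,\qquad[\mathfrak l,V]=V,\qquad[V,V]\subset\mathfrak z\subset\mathfrak l .$$
Here $\mathfrak l$ is reductive, $\mathfrak z$ is the centre of $\mathfrak k_0$, and no non-zero element of $V$ commutes with $V$. After a conjugation we may assume $\mathfrak h\subset\mathfrak l$. We identify $V$ with $V(p)$. Since $V$ and $[V,V]$ lie in $[\mathfrak k_0,\operatorname{rad}\mathfrak k_0]$, they act nilpotently on $\mathfrak k_1$.

**Lemma 5.** *The sum $T=\mathfrak l(p)+V$ is orthogonal, $V$ is spacelike, and $\mathfrak l$ acts on $V$ by skew maps. For future timelike $y\in\mathfrak l(p)$, the equation $g(I_yX,X')=g(y,[X,X'])$ defines an invertible map $I_y$ of $V$ commuting with $\mathfrak l$. If $Y+v\in C$, with $Y\in\mathfrak l$ and $v\in V$, has the null value $y+v$, then $Yv=I_yv$.*

**Proof:** Let $\ell$ be an interior point of the dual cone $C^*$. For $X\in V$ and $K\in C$, the curve $e^{t\operatorname{ad}X}K$ is a quadratic polynomial in $C$. If $\ell([X,V])=0$, its leading coefficient lies in $C\cap\ker\ell=0$. Then its linear coefficient vanishes too, because $C$ is pointed. So $X$ is central, and $X=0$. Thus $\ell([\cdot,\cdot])$ is non-degenerate on $V$, and $\ell$ is conjugate under $\exp V$ to a functional vanishing on $V$.

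It follows that the automorphism which is $1$ on $\mathfrak l$ and $-1$ on $V$ preserves $C^*$. It induces an involution of $T$ preserving the future cone. This gives the first two statements.

Let $K=Y+v\in C$ have the null value $n=y+v$. The function $g(n,\cdot)$ on $C$ is maximal at $K$, so $g(n,[K,X])=0$ for $X\in V$. For $X=v$ this says $g(Yv,v)=0$. As $y$ and the direction of $v$ are arbitrary, $\mathfrak l$ acts by skew maps. For general $X$ it says $Yv=I_yv$. $\Box$

**Definition 3.** A subspace $Q\subset\mathfrak k_1$ is *ample* if $Q\cap\Delta_n\ne0$ for all null $n$.

If $Q$ is ample, then $[Q,Q]$ is transitive. If $\mathfrak k_1$ is a direct sum of mutually commuting submodules, then one of them is ample. Indeed, $\det b_n$ factorizes and the null cone is irreducible.

**Lemma 6.** *One of the following holds.*

*(a) $V=0$ and $\mathfrak k_1=Q\oplus Q'$ with $[Q,Q']=0$. Here $Q$ is an ample irreducible submodule on which $\mathfrak z$ or a non-compact simple ideal acts non-trivially.*

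*(b) $\mathfrak l$ is compact. If moreover $V=0$, then the centralizer $Q_0$ of $\mathfrak z$ in $\mathfrak k_1$ is ample and commutes with an invariant complement.*

**Proof:** If $\mathfrak k_1=\bigoplus Q_i$ is a sum of submodules, the Jacobi identity shows that $[Q_i,Q_j]$ acts trivially on $Q_k$ for $k\ne i,j$. This includes the case $i=j$.

Let $\mathfrak s\subset\mathfrak l$ be a non-compact simple ideal. By Lemma 5 it commutes with $V$, so it is an ideal of $\mathfrak k_0$. Choose a non-zero real semisimple $H\in\mathfrak s$, and consider its top eigenspace in a non-trivial $\mathfrak s$-isotypic component of $\mathfrak k_1$. The squares of this eigenspace lie in $\mathfrak s$. So the centralizer of $\mathfrak s$ acts on it by skew maps. Hence $\mathfrak s\,\mathfrak k_1$ is completely reducible and is annihilated by $V$.

Let $Q$ be an irreducible summand of it, and $Q'$ an invariant complement in $\mathfrak k_1$. Then $\mathfrak s\subset[Q,Q]$ acts trivially on $Q'$. The $\mathfrak s$-module $[Q,Q']\subset\mathfrak k_0$ has no trivial summand, and its $H$-eigenvalues are at most half the top one on $\mathfrak s$. So it is zero. Since $\mathfrak s$ centralizes $[Q',Q']$, the ample summand is $Q$. Since $V$ centralizes $[Q,Q]$, we get $V=0$. This is (a).

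Now let $\mathfrak l$ be compact. It has bounded orbits on $\mathfrak k_0$, hence on $\mathfrak k_1$. Suppose $V=0$, and decompose $\mathfrak k_1=\bigoplus Q_i$ into irreducibles. Let $z\in\mathfrak z$ act non-trivially on $Q_1$, with eigenspaces $Q_1^\pm\subset Q_1^{\mathbb C}$, and let $j\ne1$. Only the opposite eigenspace $Q_j^-$ can have non-zero brackets with $Q_1^+$, and $[Q_j^-,Q_1^-]=0$. By the Jacobi identity, $[Q_1^+,Q_j^-]$ annihilates $Q_1^-$, and hence its dual $Q_1^+$.

So only $[Q_1,Q_1]$ acts on $Q_1$. Therefore $Q_j\not\cong Q_1$. Exchanging $1$ and $j$ shows that $[Q_1,Q_j]$ is central, so it is zero by Schur's lemma. Thus either such a $Q_1$ or $Q_0$ is ample. $\Box$

3.2 **Simple ideals.**

**Proposition 4.** *Case (a) does not occur.*

**Proof:** Put $\mathfrak c_0=[Q,Q]$. This algebra is transitive, and in this proof $\mathfrak h$ denotes its isotropy algebra. The superalgebra $\mathfrak c_0+Q$ is perfect, and simple modulo its centre. By the proof of Lemma 6 it has at most one non-compact simple even ideal $\mathfrak s$. This ideal is Hermitian, since it contains a pointed invariant cone.

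We use Kac's classification [K]. The Cartan types have non-reductive even part. The strange types have semisimple even part, so they would require $\mathfrak s\ne0$. The queer type is then excluded by the eigenvalues of $H$ above, and the periplectic type by the irreducibility of $Q$. Among the other types only $\mathfrak{psl}(m|m)$ has non-trivial central extensions, of dimension 3 for $m=2$ and 1 otherwise [I-K]. Since $\dim\mathfrak c_0\ge11$, the following pairs $(\mathfrak c_0;Q)$ remain, the first up to centre:
$$(\mathfrak{su}(r,s)+\mathfrak{su}(k);\ \mathbb C^{r+s}\otimes\mathbb C^k),\quad(\mathfrak{sp}(2b,\mathbb R)+\mathfrak{so}(a);\ \mathbb R^{2b}\otimes\mathbb R^a),\quad(\mathfrak{so}^*(2a)+\mathfrak{sp}(b);\ \mathbb H^a\otimes_{\mathbb H}\mathbb H^b),$$
$$(\mathfrak{sl}_2\mathbb R+\mathfrak g_2;\ \mathbb R^{14}),\quad(\mathfrak{sl}_2\mathbb R+\mathfrak{so}(7);\ \mathbb R^{16}),\quad(\mathfrak{so}(2,5)+\mathfrak{su}(2);\ \mathbb R^{16}).$$
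A covector at $p$ is a functional on $\mathfrak c_0$, given by a pair $(X,Y)$ through the invariant form. The radical of its form $b$ on $Q$ is the kernel of $X\otimes1+1\otimes Y$.

Choose a Cartan involution of $\mathfrak c_0$ fixing $\mathfrak h$, with $(-1)$-eigenspace $\mathfrak p\subset\mathfrak s$. It is inner, so it preserves $C$. As in Lemma 5, $T=\mathfrak p\oplus T'$ orthogonally, with $\mathfrak p$ spacelike.

For generic null $n$, the spaces $W=Q\cap\Delta_n$ form a vector bundle. Differentiating $n\chi=0$ shows that the first order variations of any non-zero $\chi\in W$ span a copy of $E_n\chi$ in $Q/W\subset S/\Delta_n$. Thus
$$9\le\dim Q/W\le16. \tag{6}$$
Below we use the standard lists of maximal subalgebras of compact simple Lie algebras.

*The unitary series.* Write $Q=\mathbb C^m\otimes\mathbb C^{m'}$ with $m\ge m'$. Then $W$ is a sum of tensor products of eigenspaces, of dimensions $e_i$ and $e_i'$. Varying a decomposable $\chi$ gives $(m-e_i)+(m'-e_i')\ge5$. By (6),
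$$e_i(m'-e'_i)+e_i'(m-e_i)\le mm'-\sum e_je_j'\le8 .$$
Hence $\min(e_i,e_i')=1$. So $\sum e_je'_j\le m+m'-1$, and $(m-1)(m'-1)\le8$. If $m'=3$, then $m-e_i\ge3$ for all $i$, and $mm'-\sum e_je_j'\ge9$. Therefore $m'\le2$ and $m+m'\ge7$.

The larger simple factor meets $\mathfrak h$ in a compact subalgebra of codimension $\le11$. So $m\le6$ and $\mathfrak h\supset\mathfrak{su}(m-1)$, which acts on $T$ as $\mathbb C^{m-1}$ plus a trivial module. It acts trivially on $Q'$. If $m=6$, then $S=\mathbb C+\mathbb C^5+\mathbb C^{10}$, and $N\le12$.

If $m=5$, then $Q=2(\mathbb C+\mathbb C^4)$ and $S=Q+2\mathbb R^6$. Take a null vector $n$ fixed by $\mathfrak{su}(4)$. Then $W_n\supset\mathbb C+\mathbb C^4$. By invariance, $\theta_n=e\wedge\kappa'$, where $e$ is a fixed unit vector and $\kappa'$ is a multiple of the Kähler form of $\mathbb C^4$. The operator $B(e)=4\kappa'$ stretches $\mathbb C$ twice as much as $\mathbb C^4$. But $|B(e)\chi|^2=A_n(e,e)$ for all unit $\chi\in W_n$. So $\theta_n=0$, a contradiction.

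*The other series.* We have $\dim\mathfrak p\le10$, and the orbit of the centralizer of $\mathfrak s$ has dimension $\le11-\dim\mathfrak p$. This leaves $\mathfrak s=\mathfrak{sp}(4,\mathbb R)$, $\mathfrak{so}^*(6)$, $\mathfrak{sl}_2\mathbb R$ or $0$.

Let $\mathfrak s=\mathfrak{sp}(4,\mathbb R)$, and take a timelike covector $\ell\in T'^*$. Its $\mathfrak s$-component lies in the compact torus of some $\mathfrak{sl}_2\mathbb R+\mathfrak{sl}_2\mathbb R$ stable under the involution. Choose non-zero $w_1,w_2\in\mathfrak p$ in the two summands. On the plane $\ell+t_1w_1+t_2w_2$, the determinant of $b$ is a non-zero polynomial $f_1(t_1)f_2(t_2)$. It cannot vanish on the ellipse of null covectors.

Let $\mathfrak s=\mathfrak{so}^*(6)$, so that $b\le2$. If $b=1$, then $\dim\mathfrak h=7$, and $\mathfrak h$ does not contain the ideal $\mathfrak{sp}(1)$. It would project onto a subalgebra of $\mathfrak u(3)$ of dimension 6 or 7, and there is none. If $b=2$, then $\mathfrak r=\mathfrak{sp}(2)$ has isotropy $\mathfrak{so}(4)$, which fixes no spinor. So $\mathfrak k_1=Q=3\,\mathbb H^2$. For generic null $n\perp\mathfrak r(p)$ we cannot have $W_n=\Delta_n$, since differentiation would give $N=32$. Hence $W_n=\mathbb H^2$, and Lemma 4 gives a flux-free vector.

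If $\mathfrak s=\mathfrak{sl}_2\mathbb R$, the orbit of the centralizer has dimension 8 or 9. If $\mathfrak s=0$, the orbit of $\mathfrak{sp}(b)$ has dimension 10 or 11, and $b\ge3$ by (6). Apart from two cases treated below, there is then a simple ideal $\mathfrak r$ whose isotropy contains a subalgebra $\mathfrak r_0$ from the following table.

| $\mathfrak r\supset\mathfrak r_0$ | $\dim Q$ | $\dim Q^{\mathfrak r_0}$ | $\dim S^{\mathfrak r_0}$ |
|---|---|---|---|
| $\mathfrak{so}(6)\supset\mathfrak{so}(4)$ | 12 | 4 | 4 |
| $\mathfrak{so}(6)\supset\mathfrak{so}(3)+\mathfrak{so}(3)$ | 12 | 0 | 0 |
| $\mathfrak{so}(a)\supset\mathfrak{so}(a-1)$, $a=9,10$ | $2a$ | 2 | 0 |
| $\mathfrak g_2\supset\mathfrak{so}(4)$ | 14 | 0 | 0 |
| $\mathfrak{sp}(3)\supset\mathfrak{sp}(2)$, $\mathfrak s=0$ | 12 | 4 | 6 |
| $\mathfrak{sp}(3)\supset\mathfrak{sp}(2)$, $\mathfrak s\neq0$ | 24 | 8 | 6 |

The last column uses that $\mathfrak r_0$ acts on $T$ as on $\mathfrak r/\mathfrak r_0$, up to trivial summands. It acts trivially on $Q'$, so
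$$0\le N-\dim Q\le\dim S^{\mathfrak r_0}-\dim Q^{\mathfrak r_0}.$$
No row allows $N>16$.

The first remaining case is $\mathfrak{sl}_2\mathbb R+\mathfrak{so}(5)$. By (6), the generic $W$ is a line. But generically $Y\ne0$, and then $b_n\ge0$ forces $X$ to be invertible. So $1\otimes Y$ is invertible and skew on $W$, and $\dim W$ is even.

The second is $\mathfrak{sl}_2\mathbb R+\mathfrak{su}(2)+\mathfrak{sp}(2)$. Write covectors as $w+(t,x,Y)$, where $w\in\mathfrak p$ and $(t,x,Y)$ lies in the 9-dimensional space $T'^*\subset\mathfrak{so}(2)+\mathfrak{su}(2)+\mathfrak{sp}(2)$. The eigenvalues on $Q$ are
$$i\left(\pm\sqrt{t^2-|w|^2}\pm|x|\pm y_j\right),$$
where $\pm iy_1,\pm iy_2$ are those of $Y$. The null cone is invariant under the rotations of $\mathfrak p$. So it has an equation $t^2-|w|^2=f(t,x,Y)$, with $f$ a quadratic form of rank $\ge8$. One of the eigenvalues vanishes on it.

The form $|x|^2$ has rank 2 or 3, so $f|x|^2$ is not a square. Hence $y_1^2$, $y_2^2$ are the conjugate algebraic functions $(\sqrt f\pm|x|)^2$. On the subspace $t=x=0$, of dimension $\ge5$, they coincide. This means that $Y\in\mathfrak{sp}(2)=\Lambda^2\mathbb R^5$ is decomposable. But a linear space of decomposable 2-forms on $\mathbb R^5$ has dimension at most 4. $\Box$

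3.3 **A central timelike Killing field.** We are now in case (b). In particular, $\mathfrak l$ preserves a scalar product on $\mathfrak k_1$.

**Lemma 7.** *If $V\ne0$, then $[V,V]=\mathbb RZ$ for a future unit timelike field $Z$ acting trivially on $\mathfrak k_1$. The space $S_1=V\cdot\mathfrak k_1\ne0$ is annihilated by $V$, and $[\psi,\psi]\in\mathbb RZ$ for $\psi\in S_1$.*

**Proof:** Let $y\in\mathfrak l(p)$ be future timelike, and scale $X_0\in V$ so that $y+I_yX_0$ is null. Apply $e^{\operatorname{ad}X_0}$ to an element of $C$ with this value. By Lemma 5 we get $K\in C\cap\mathfrak l$ with
$$KX_0=I_yX_0,\qquad K(p)=y-m(X_0),\qquad\text{where } m(X):=\tfrac12[KX,X].$$
For all $X\in V$, the element $e^{-\operatorname{ad}X}K=K+KX+m(X)$ lies in $C$. Hence $m(X)\in C$, and $I_{y'}K\le0$ for all future timelike $y'$.

A suitable finite sum $H$ of such elements $K$ is invertible on $V$. Therefore $I_y=JP_y$ with $P_y>0$, where the complex structure $J=H/|H|$ does not depend on $y$. It commutes with $\mathfrak l$ and preserves the bracket on $V$.

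If all $P_y$ are scalar, then $[V,V]$ is a line. Otherwise let $X_1$, $X_2$ be eigenvectors of some $P_y$ with distinct eigenvalues, and take $X_0$ proportional to $X_1+tX_2$, $t\ne0$. On their span, $K=I_y$ and $2g(y,m(X))=-|KX|^2$. So the causal vector $K(p)+KX+m(X)$ has the same norm as $m(X)-m(X_0)$. The differential of $m$ at $X_0$, restricted to the span, thus has no spacelike values and has rank $\le1$.

Let $m_{ij}$ be the polarization of $m$ on $X_i,X_j$. We have shown that $m_{11}+tm_{12}$ and $m_{12}+tm_{22}$ are parallel for all $t$. Since $g(y,m_{12})=0\ne g(y,m_{11})$, it follows that $m_{12}=0$ and $m_{11}\parallel m_{22}$. That is, $[JX_1,X_2]=0$ and $[JX_1,X_1]\parallel[JX_2,X_2]$. So again $[V,V]$ is a line, spanned by a causal field $Z$.

Suppose that $Z$ is null, and let $a\in\exp\mathfrak l$. The causal vector $(aK)(p)+t\,aKX_0+t^2m(X_0)$ has norm
$$|(aK)(p)|^2+t^2\left(|KX_0|^2+2g((aK)(p),m(X_0))\right).$$
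The bracket is therefore $\le0$, and it vanishes for $a=1$. Hence $g([\mathfrak l,K],Z)=0$ at $p$. These $K$, together with $\mathfrak h$ and $Z$, span $\mathfrak l$. So $g([\mathfrak k_0,\mathfrak k_0],Z)=0$, which means that $Z$ is parallel. This contradicts $\mathrm{Ric}(Z,Z)>0$.

The field $Z$ acts nilpotently on $\mathfrak k_1$ and fixes all squares, so it acts trivially. For $X\in V$, the square of $e^{tX}\varepsilon$ has degree $\le2$ in $t$. Thus $X^2=0$ on $\mathfrak k_1$, and $V\cdot S_1=0$. Finally $[X\varepsilon,X'\varepsilon']=X[\varepsilon,X'\varepsilon']$ lies in $V+\mathbb RZ$ and commutes with $V$. $\Box$

If $V\neq0$, we can thus write
$$Z=\sum[\varepsilon_a,\varepsilon_a], \tag{7}$$
where $(\varepsilon_a)$ is a basis of $S_1$ and $\sum\varepsilon_a\otimes\varepsilon_a$ is invariant.

If $V=0$, we construct a central unit timelike field (7) from a basis of $Q_0$. The invariant closed 1-forms are parallel. They form a spacelike subspace, because $\mathrm{Ric}$ is positive on causal vectors. As $Q_0$ is ample, some positive definite tensor in $\mathrm{Sym}^2Q_0$ has a bracket annihilated by all these forms. Average this tensor over $\exp\mathfrak l$ and normalize. The resulting $Z$ is still annihilated by these forms, and it acts trivially on $\mathfrak k_1$.

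In both cases let $\omega=\sum\Omega_{\varepsilon_a}$. This 2-form is invariant. For $\varepsilon\in\mathfrak k_1$ and $K=[\varepsilon,\varepsilon]$ put
$$\alpha_\varepsilon=\iota_Z\Omega_\varepsilon,\qquad\eta_\varepsilon=\alpha_\varepsilon+\iota_K\omega .$$
By Theorem 1, $\eta_\varepsilon$ is closed. Using $\sum e^i\beta_{e_i}=F/12$ and $\beta_Z=\frac16\iota_ZF-\frac1{12}Z\wedge F$, we compute
$$\operatorname{div}\alpha_\varepsilon=4(\varepsilon,(\nabla Z)\varepsilon)+2(\varepsilon,(\tfrac1{12}ZF-\beta_Z)\varepsilon)=-4(\varepsilon,L_Z\varepsilon)=0 .$$

Moreover $\iota_Z\omega=0$. For $V\ne0$ this follows from Theorem 1. For $V=0$, the constant $\omega(K,Z)=\eta_\varepsilon(Z)$ is the value on $Z$ of the average of $\eta_\varepsilon$, and so vanishes.

These forms therefore descend to the local Riemannian quotient $\bar M=M/Z$. With the scalar product $\langle\cdot,\cdot\rangle=b_Z$ on $S$ we have, for orthogonal $w,w'\perp Z$,
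$$g(K,w)=\langle\varepsilon,Zw\varepsilon\rangle,\qquad\alpha_\varepsilon(w)=\langle\varepsilon,w\varepsilon\rangle,\qquad\Omega_\varepsilon(w,w')=-\langle\varepsilon,Zww'\varepsilon\rangle. \tag{8}$$
In particular $|\iota_w\omega|\le|w|$.

By Lemmas 5 and 7, $\bar M$ is a Riemannian product $V\times\bar M_0$, where $\bar M_0$ is the $\mathfrak l$-orbit. An invariant symmetric tensor on $\bar M$ is conserved along the null geodesics with initial vectors $Z\pm e$. Separating the even and odd parts in $e$ shows that it is a Killing tensor on $\bar M$. Since the $V$-velocity of a geodesic is constant, we obtain:

**(I)** Every $\mathfrak h$-invariant quadratic form on $V$ is $\mathfrak l$-invariant. In particular $V^{\mathfrak h}=0$.

**(II)** A vector of $T_p\bar M_0$ which is $\mathfrak h$-invariant, or lies in the image of an $\mathfrak h$-equivariant map $V\to T_p\bar M_0$, extends to a Killing field of constant length.

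Let $\mathfrak l'=[\mathfrak l,\mathfrak l]$, and let $\mathfrak m\subset T_p\bar M_0$ be its space of values.

**Proposition 5.** *For $w\in\mathfrak m$ we have $|\iota_w\omega|=|w|$, and $\eta_\varepsilon(w)=0$ for all $\varepsilon\in\mathfrak k_1$.*

**Proof:** Write the Laplacian of $\bar M$ as $\Delta_V+\Delta_0$. Consider a finite-dimensional orthogonal $\mathfrak l$-module of functions on $\bar M_0$ without $\mathfrak l'$-invariants. It contains no non-zero harmonic function. Indeed, the compact closure of the orbit of such a function would contain a harmonic function with a local maximum at $p$.

For $K\in\mathfrak k_0$ let $K'$ be its $\mathfrak l'$-component, and fix an invariant scalar product on $\mathfrak l'$. An $\mathfrak h$-invariant $Y\in\mathfrak l'$ defines functions
$$f^Y_K(ap)=\langle Y,a^{-1}K'\rangle$$
on $\bar M_0$. All equivariant linear maps from $\mathfrak l'$ to functions on $\bar M_0$ arise in this way. Moreover $df_K^Y=\iota_K\omega_Y$ for an invariant 2-form $\omega_Y$.

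The function $\operatorname{div}\iota_K\omega$ is equivariant and linear in $K$. By (I) it equals some $f^{Y_0}_K$ up to a constant. By the first paragraph we can solve $\Delta_0f^Y=f^{Y_0}$. Put $\omega'=\omega-\omega_Y$. Then $\iota_K\omega'$ has constant divergence, which is zero for $K\in\mathfrak l'$.

The primitives of the closed forms $\alpha_\varepsilon+\iota_K\omega'$ span a finite-dimensional $\mathfrak k_0$-module $\mathcal P$. The Laplacian maps $\mathcal P$ to constants, and $\Delta_V$ is nilpotent on $\mathcal P$. So $\Delta_0$ is nilpotent on $\mathcal P$. The module $\mathfrak l'\mathcal P$ embeds by $d$ in a quotient of $\mathrm{Sym}^2\mathfrak k_1$, so it is orthogonal. By the first paragraph it vanishes on $\bar M_0$. Therefore
$$\alpha_\varepsilon(w)+\omega'(K,w)=0\qquad\text{for }w\in\mathfrak m .$$

By (8), this says that $\mathfrak k_1$ is isotropic for the symmetric operator $w-Zw'$, where $w'=\iota_w\omega'$. The square of this operator has eigenvalues $(|w|\pm|w'|)^2$. Since $N>16$, the operator is singular. Hence $|\iota_w\omega'|=|w|$.

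Let $(U_a)$ be an orthonormal basis of $\mathfrak l'$. The $\mathfrak l$-invariant field $\Xi=\sum f^Y_{U_a}\,\iota_{U_a}\omega'$ has divergence $\sum g(\iota_{U_a}\omega_Y,\iota_{U_a}\omega')$. Its divergence along $\bar M_0$ vanishes by (II). Its divergence along $V$ at $p$ is $\sum\omega'([X_i,Y],X_i)$, for an orthonormal basis $(X_i)$ of $V$. By (I) the symmetric map $JY$ of $V$ commutes with $\mathfrak l$. So $Y\in\mathfrak l'$ acts trivially on $V$, and this term vanishes too. Hence
$$\sum|\iota_{U_a}\omega|^2=\sum|\iota_{U_a}\omega'|^2+\sum|\iota_{U_a}\omega_Y|^2 .$$
Since $|\iota_w\omega|\le|w|=|\iota_w\omega'|$ on $\mathfrak m$, we get $\iota_w\omega_Y=0$ there. $\Box$

**Proposition 6.** *$\bar M$ is flat and $\iota_ZF=0$. Moreover $V\ne0$, $\mathfrak l$ acts on $\bar M_0$ by translations, and $dZ$ is a 2-form on $V$.*

**Proof:** Let $w\in\mathfrak m$ be a unit vector and $w'=\iota_w\omega$. By Proposition 5 and (8), $Zww'\varepsilon_a=-\varepsilon_a$ for all $a$. If $V=0$, this puts $[Q_0,Q_0](p)$ in the span of $Z,w,w'$, although $Q_0$ is ample. So $\mathfrak m=0$ in this case.

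Let $V\ne0$, and suppose that $w'\perp V$. Take $y=Z+sw'$ with $0<s<1$, a null vector $n=y+v$ with $v\in V$, and $\varepsilon\in W_n$ whose square $K$ has value $n$. Put
$$X_0=I_y^{-1}v,\qquad\psi=X_0\cdot\varepsilon\in S_1,\qquad K'=[\psi,\varepsilon],\qquad\Omega'=\Omega_{\psi,\varepsilon}.$$
Polarizing $\iota_K\Omega_\varepsilon=0$ gives
$$\iota_{[\psi,\psi]}\Omega_\varepsilon+\iota_K\Omega_\psi+4\iota_{K'}\Omega'=0 .$$
As $Zww'\psi=-\psi$, we have $\iota_w\Omega_\psi=|\psi|^2\iota_w\omega$. So $\eta_\varepsilon(w)=0$ implies $\Omega'(K',w)=0$.

On the other hand $K'=\frac12[X_0,K]$. By Lemma 5 its value lies in $-\frac12v+\mathbb RZ$, and it is orthogonal to $n$. Hence
$$-2K'(p)=v+|v|^2Z=n-sw'-s^2Z .$$
Now $\Omega'(n,w)=0$, because $n\varepsilon=0$. Next, $\Omega'(Z,w)=g(K',w')=0$, because $w\psi=Zw'\psi$. Finally $\Omega'(w',w)=-\langle\psi,\varepsilon\rangle=\frac12|v|^2$. So $\Omega'(K',w)=\frac s4|v|^2\neq0$, a contradiction.

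Thus the $V$-component of $\iota_w\omega$ defines an injective $\mathfrak h$-equivariant map $\mathfrak m\to V$. The complement of $\mathfrak m$ in $T_p\bar M_0$ is fixed by $\mathfrak h$. By (II), $T_p\bar M$ has an orthonormal basis which extends to Killing fields $\xi_i$ of constant length. Therefore $\mathrm{scal}_{\bar M}=\sum|\nabla\xi_i|^2$. But O'Neill's formula and (1) give
$$\mathrm{scal}_{\bar M}=\mathrm{scal}_M-\mathrm{Ric}(Z,Z)=-\tfrac12|\iota_ZF|^2\le0 .$$
So $\iota_ZF=0$. The same argument applies at every point, so the $\xi_i$ are parallel and $\bar M$ is flat.

A compact transitive Lie algebra of Euclidean motions consists of translations. So $\mathfrak l'\subset\mathfrak h$, and $dZ(X,X')=-g(Z,[X,X'])$ is a form on $V$. It is non-zero because $\mathrm{Ric}(Z,Z)>0$. $\Box$

3.4 **The flat quotient.**

**Proposition 7.** *$M$ is one of the Gödel universes of Example 3.*

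**Proof:** By (1), $F$ and $dZ$ are harmonic forms of constant norm on the flat space $\bar M$. So they are constant. Use the frame consisting of $Z$ and the horizontal lifts of a parallel orthonormal frame $(e_i)$.

Multiplication by $Z$ makes $S$ a Hermitian space $\mathbb C^{16}$, on which the $e_i$ act antilinearly. Put $\Sigma=Z\cdot\nabla Z$ and define the traceless Hermitian operators
$$\Phi=\tfrac18F+\tfrac12\Sigma,\qquad\hat\Phi=\sum e_i\Phi e_i=\tfrac14F-3\Sigma. \tag{9}$$
Since $L_Z\varepsilon=0$, the Killing equation in the direction $Z$ is $\hat\Phi\varepsilon=0$. For horizontal $X$ we have $\nabla_X=\partial_X+\frac12(\Sigma X+X\Sigma)$. So the Killing spinors are the solutions on $\bar M$ of
$$\hat\Phi\varepsilon=0,\qquad\partial_X\varepsilon=-\Phi X\varepsilon. \tag{10}$$
Thus $\mathfrak k_1$ is the largest subspace of $\ker\hat\Phi$ which the antilinear maps $\Phi X$ preserve and on which they commute. It is a complex subspace, of dimension $\ge9$. Also $S_1=\Phi V\mathfrak k_1$, where $V$ now acts by Clifford multiplication.

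Consider the complex symmetric bilinear map
$$P(\varepsilon,\varepsilon')(X)=\langle\varepsilon,X\varepsilon'\rangle+i\langle\varepsilon,ZX\varepsilon'\rangle .$$
Call a complex subspace *pure* if $P$ vanishes on it. By Lemma 7 and Theorem 1, $S_1$ is pure. Let $U=\{u\in S\mid P(u,\mathfrak k_1)=0\}$, so that $U^\perp=T_p\bar M\cdot\mathfrak k_1$. The complex span of $T_p\bar M\cdot u$ has dimension 9 if $u$ is not pure, and the corresponding span for a pure plane has dimension 8. As $\dim_{\mathbb C}\mathfrak k_1^\perp\le7$, the space $U$ is zero or a pure line.

A translation $y$ along $\bar M_0$ is a symmetry commuting with $\mathfrak k_0$. So it acts on $\mathfrak k_1$ by the skew map $-\Phi y$. The form $\alpha_\varepsilon$ is now closed and coclosed, so its components are harmonic. On them $\Delta_V$ is nilpotent and $\Delta_0$ is a sum of squares of commuting skew maps. Hence they are independent of $y$, as is $K$.

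By (8), $P(\Phi y\varepsilon,\varepsilon)=0$ on $\mathfrak k_1$. This expression is sesquilinear, so $\Phi y\,\mathfrak k_1\subset U$. A skew antilinear map has even complex rank, and therefore $\Phi y\,\mathfrak k_1=0$.

It follows that $\Phi(U^\perp)=S_1$, and by symmetry $\Phi(S_1^\perp)\subset U$. Let $u\in U\cap S_1$, $\varepsilon\in\mathfrak k_1$ and $X\in V$. Then $[u,\varepsilon]\in\mathfrak h+\mathbb RZ$, so $[u,L_X\varepsilon]=[X,[u,\varepsilon]]$ lies in $\mathbb RZ\cap V=0$. Thus $u\perp S_1$ and $u=0$. So $U^\perp+S_1^\perp=S$, and the image of $\Phi$ lies in the pure subspace $S_1+U$.

The maximal pure subspaces have dimension 5 or 4, and those of each dimension form a single $Spin(10)$-orbit [Ku]. Their stabilizers induce $SU(5)$ and $SU(4)$ on them. So we may assume that $\Phi$ is diagonal in the basis of joint eigenvectors of the involutions $Z\kappa_j$.

Label this basis by $\emptyset$ (all eigenvalues $+1$), by $i$ (only the $i$-th is $+1$), and by $ij$ (only the $i$-th and $j$-th are $-1$). Multiplication by vectors joins $\emptyset$ to $i$, $i$ to $ij$, and disjoint pairs to each other. The eigenvalue of $\hat\Phi$ at a label is twice the sum of the eigenvalues of $\Phi$ at its five neighbours.

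The support of $\Phi$ may be taken in $\{1,\dots,5\}$ or equal to $\{\emptyset,12,13,23\}$. In the second case, the eight labels $4,5,14,15,24,25,34,35$ have exactly one neighbour in the support, and $N\le16$.

So $\Phi$ has eigenvalues $\sigma_i$ at the labels $i$, with $\sum\sigma_i=0$, and vanishes elsewhere. Then $\hat\Phi$ vanishes at $\emptyset$ and $i$, and equals $2(\sigma_i+\sigma_j)$ at $ij$. Solving (9) gives $dZ=-\sigma$ and $F=\kappa\wedge\sigma$. Since $\Phi X\Phi=0$ and $\hat\Phi\Phi=0$, every element of $\ker\hat\Phi$ extends to a solution of (10). Hence
$$N=12+2\,\#\{i<j\mid\sigma_i+\sigma_j=0\}.$$

We need at least three such pairs, with $\sigma\ne0$ and $\sum\sigma_i=0$. If three $\sigma_i$ vanish, we get the first vector of (5). If exactly two vanish, there is only one pair. If exactly one vanishes, we get the second vector. If none vanishes, we get the third. $\Box$

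3.5 **The classification.** We can now state and prove the main result.

**Theorem 2.** *A background of eleven-dimensional supergravity with more than 16 Killing spinors is locally isomorphic to one of the following:*

1. *a Freund–Rubin space $AdS_4\times S^7$ or $AdS_7\times S^4$;*
2. *a homogeneous plane wave $M(\theta,\chi)$, where $\theta$ is a 3-form on $\mathbb R^9$ and $\chi$ is a unit spinor;*
3. *one of the three Gödel universes of Example 3.*

*Conversely, each of these spaces has more than 16 Killing spinors.*

**Corollary 1.** *Let a warped product of $AdS_d$, $d\ge2$, carry a 4-form invariant under $\mathfrak{so}(2,d-1)$. If it has more than 16 Killing spinors, then it is flat or locally a Freund–Rubin space.*

In contrast to the results surveyed in [G-G-P2], no compactness of the internal space is assumed here.

**Proof (of Theorem 2 and Corollary 1):** If there is a flux-free null vector, Propositions 1 and 3 give cases 2 and 1. If there is none, Proposition 7 gives case 3. The converse is contained in 1.3.

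In the corollary, a null vector tangent to $AdS_d$ is flux-free, and $F=F_0$. So either $F=0$ and $M$ is flat, or Proposition 3 applies. $\Box$

**Remark:** Different pairs $(\theta,\chi)$ can define isomorphic waves. We have not determined the exact value of $N$ as a function of $(\theta,\chi)$.
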